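\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\HHH}{{\mathbb H}^3}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\arccosh}{arccosh}
\DeclareMathOperator{\CAT}{CAT}

\begin{document}

\title[Sweepouts of Hyperbolic Convex Cores]{Sweepouts of Hyperbolic Convex Cores and Euler Characteristics of Subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
List a set of generators of a Kleinian group, and record the largest value of $-\chi$ among the subgroups generated by initial segments of the list. We call the least value that can be recorded the Euler width $\kappa$ of the group. We prove that the min-max width of a finite volume hyperbolic 3-manifold is comparable to $\kappa+1$, with universal constants. The upper bound holds for convex cores in general, even when the fundamental group is infinitely generated, and shows that a ball of radius $R$ embedded in the convex core satisfies $\cosh R\le 2\kappa+8$. The Euler width is less than the rank and can stay bounded as the rank grows, so this strengthens a conjecture of McMullen. The two bounds together show that regular covers of a closed hyperbolic 3-manifold are expanders exactly when their Euler widths grow linearly.
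\end{abstract}

\maketitle

\section{Introduction}

This paper compares two ways of building up a hyperbolic 3-manifold a little at a time. One can fill it by a growing region and keep track of the area of the boundary. One can also fill its fundamental group by a growing subgroup and keep track of the Euler characteristic. We show that the two processes have the same cost, up to universal constants. Throughout, hyperbolic 3-manifolds are complete, connected and orientable.

For a finitely generated subgroup $H$ of a torsion-free Kleinian group $\Gamma$, put $\chi_-(H)=\max\{0,-\chi(H)\}$. The \emph{Euler width} of $\Gamma$ is
$$\kappa(\Gamma)=\min_{g_1,g_2,\ldots}\ \sup_i\ \chi_-\bigl(\langle g_1,\ldots,g_i\rangle\bigr),$$
where the minimum is over all finite or infinite sequences that generate $\Gamma$. The length of the sequence is not counted. For $\Gamma\neq1$ we have $\kappa(\Gamma)\le\rank(\Gamma)-1$.

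An \emph{$(A,\delta)$-chain} in a hyperbolic 3-manifold $N$ is a sequence of sets $\emptyset=E_0\subset E_1\subset\cdots\subset E_n$, each of perimeter at most $A$, with $\vol(E_{i+1}-E_i)\le\delta$. If $N$ has finite volume, its \emph{width} $W(N)$ is the infimum of those $A$ such that for every $\delta>0$ some $(A,\delta)$-chain ends with $N$. This is a discrete form of the min-max width: a Morse function whose level sets have area at most $A$ provides such chains. The main theorem is the following.

\begin{theorem}\label{main}
There is a universal constant $c>0$ such that every hyperbolic 3-manifold $N$ of finite volume satisfies
$$c\,\kappa(\pi_1N)\le W(N)\le 4\pi\,\kappa(\pi_1N)+14\pi .$$
\end{theorem}

The motivation comes from a conjecture about the convex core $C(N)$.

\begin{conjecture}[McMullen \cite{bielefeld}]\label{mcm}
The radius of a ball embedded in $C(N)$ is bounded in terms of the rank of $\pi_1N$.
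\end{conjecture}

Bounds depending on the topological type of $N$ were found by Kerckhoff and Thurston \cite{KT} for surface groups, by Fan \cite{fan} for books of $I$-bundles and acylindrical manifolds, and by Bowditch \cite{bowditch} in general. For closed manifolds, White \cite{white} bounded the \emph{least} injectivity radius in terms of the rank, and Bachman, Cooper and White \cite{BCW} bounded embedded balls in terms of the Heegaard genus. Biringer and Souto \cite{BS} proved the conjecture with a bound that also depends on a lower bound for the injectivity radius. Zevenbergen \cite{zev} proved it for closed arithmetic manifolds.

Our upper bound applies to convex cores of any volume. It gives Conjecture \ref{mcm} with the rank replaced by the Euler width, which can be far smaller (Remark \ref{example}).

\begin{corollary}\label{ballintro}
Let $N$ be any hyperbolic 3-manifold. If $C(N)$ contains an embedded ball of radius $R$, then $\cosh R\le 2\kappa(\pi_1N)+8$.
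\end{corollary}

The gain in passing from the rank to the Euler width is that the estimate on sweepouts acquires a converse. For instance, Lackenby \cite{lack1,lack2} related expansion of covers to the growth of their rank and Heegaard genus. With the Euler width, the relation becomes an equivalence.

\begin{corollary}\label{tauintro}
Let $N_i$ be regular covers of a closed hyperbolic 3-manifold, of finite degrees $d_i\to\infty$. The Cheeger constants of the $N_i$ are bounded away from zero if and only if $\liminf\kappa(\pi_1N_i)/d_i>0$.
\end{corollary}

The closest precedent for Theorem \ref{main} is the work of Hoffoss and Maher \cite{HM}, who compare areas of sweepouts with the topological width of Scharlemann and Thompson \cite{ST}. Our lower bound starts with a discretization like theirs. A different width for groups, defined through ranks, was introduced by Freedman \cite{freedman}. The upper bound adapts the shrinkwrapping of Calegari and Gabai \cite{CG}, in the ruled form due to Soma \cite{soma}, which builds on Bonahon's simplicial hyperbolic surfaces \cite{bonahon}. We also use Gromov's $\mu$-bubbles \cite{gromov}, and a cut and paste argument for nested families of the kind used by Chambers and Liokumovich \cite{CL}.

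Section 2 collects the tools. The upper bound is proved in \S3 and the lower bound in \S4. The corollaries are deduced in \S5.

\section{Background Material}

\subsection{Euler Characteristics of Subgroups}

By a \emph{3-manifold group} we mean a finitely generated subgroup $H$ of the fundamental group of an orientable aspherical 3-manifold. By Scott \cite{scott}, $H$ is the fundamental group of a compact aspherical 3-manifold, so it is finitely presented and has an Euler characteristic. By Lott and Lück \cite{LL}, together with geometrization,
$$\chi_-(H)=b_1^{(2)}(H),$$
and all $L^2$-Betti numbers of a finite volume hyperbolic 3-manifold vanish.

For a space $Z$ mapping to a classifying space of a group $\Gamma$, let $b_1(Z;\Gamma)$ be the first $L^2$-Betti number of the induced $\Gamma$-cover. The underlying dimension is additive in exact sequences. If $Z$ is connected and $\pi_1Z$ has image $H$ in $\Gamma$, then
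\begin{equation}\label{betti}
b_1^{(2)}(H)\le b_1(Z;\Gamma)\le\rank(\pi_1Z),
\end{equation}
with equality on the left when $\pi_1Z$ injects. See \cite[Chapter 6]{luck}.

\begin{lemma}\label{onegen}
If $G$ is a 3-manifold group generated by a finitely generated subgroup $H$ and one more element, then $\chi_-(G)\le\chi_-(H)+1$.
\end{lemma}

\begin{proof}
Let $Z$ be the wedge of a $K(H,1)$ and a circle, so that $\pi_1Z$ maps onto $G$. Attaching a 1-cell raises $b_1(\,\cdot\,;G)$ by at most one. Now apply (\ref{betti}).
\end{proof}

We also need Simon's conjecture. It follows from geometrization and the Tameness Theorem of Agol \cite{agol} and Calegari--Gabai \cite{CG}, by an argument of Long and Reid given in \cite{canary}.

\begin{theorem}\label{simon}
Let $M$ be a compact, orientable, irreducible 3-manifold. Every cover of the interior of $M$ with finitely generated fundamental group is homeomorphic to the interior of a compact 3-manifold.
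\end{theorem}

\subsection{Sets of Finite Perimeter}

We use the compactness, lower semicontinuity and coarea theorems for sets of finite perimeter \cite{maggi}, and the inequality
\begin{equation}\label{submod}
\Per(E\cap F)+\Per(E\cup F)\le\Per(E)+\Per(F).
\end{equation}
Inclusions involving such sets are understood up to measure zero.

Let $h$ be a smooth bounded function on a hyperbolic 3-manifold. Suppose that $F$ minimizes $\Per(F)-\int_Fh$ against all changes supported in a ball of some fixed small radius. Then $F$ may be taken to be a closed region with smooth boundary, whose principal curvatures add up to $h$. Our sign convention gives round balls positive principal curvatures. Moreover, at each point of $F$ where the injectivity radius is at least $\epsilon$, the $\epsilon$-ball meets $F$ in a volume bounded below independently of the point. See \cite[Part III]{maggi} and \cite{morgan}.

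Once $A$ and $\delta$ are fixed, we call a set \emph{reachable} if it is the last term of an $(A,\delta)$-chain.

\begin{lemma}\label{trim}
If $Z$ is contained in a reachable set, then $Z$ is contained in a reachable set of perimeter at most $\Per(Z)$.
\end{lemma}

\begin{proof}
Let $E_0,\ldots,E_n$ be a chain with $Z\subset E_n$. Let $Z^*$ have least perimeter among sets lying between $Z$ and $E_n$. Each $E_i\cup Z^*$ is such a set, so (\ref{submod}) gives $\Per(E_i\cap Z^*)\le\Per(E_i)$. Hence the sets $E_i\cap Z^*$ form a chain ending with $Z^*$.
\end{proof}

\begin{lemma}\label{halfball}
Let $B$ be an embedded ball of radius $R$. If for every $\delta>0$ the last term of some $(A,\delta)$-chain contains $B$, then $2\pi(\cosh R-1)\le A$.
\end{lemma}

\begin{proof}
Some term of each chain fills half the volume of $B$, up to an error $\delta$. Letting $\delta\to0$, we obtain a subset of $B$ with exactly half its volume and with perimeter at most $A$ inside $B$. Among such subsets, a half ball has least perimeter inside $B$ \cite{BCW}. An equatorial disk has area $2\pi(\cosh R-1)$.
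\end{proof}

\subsection{Curvature Bounds and Straight Surfaces}

Let $0<\eta<1$. A closed region $Y$ with smooth boundary in a hyperbolic 3-manifold is \emph{$\eta$-convex} if the second fundamental form of $\partial Y$ has determinant less than $\eta^2$ wherever it is negative semidefinite. Saddle points are unrestricted.

Alexander, Berg and Bishop \cite{ABB} proved that a Riemannian manifold with boundary is locally $\CAT(k)$ in its length metric, provided that $k$ bounds the sectional curvatures of the interior, and also those of the boundary along planes all of whose normal curvature vectors point outward. By the Gauss equation, an $\eta$-convex region is locally $\CAT(\eta^2-1)$.

For polyhedral boundary points we will use the following criterion.

\begin{lemma}\label{link}
Let $L\subset S^2$ be a polygonal disk that lies in no open hemisphere. Then the closure $D$ of $S^2-L$ is $\CAT(1)$ in its length metric.
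\end{lemma}

\begin{proof}
The disk $D$ is compact and locally $\CAT(1)$. If it is not $\CAT(1)$, it contains an isometrically embedded circle $\gamma$ of length less than $2\pi$ \cite[II.4.16]{BH}. The polygon $\gamma$ divides $S^2$ into a disk $\Delta\subset D$ and a disk $\Delta'\supset L$. Since $\gamma$ is locally shortest in $D$, the angles of $\Delta$ are at least $\pi$. By Gauss--Bonnet, $\Delta'$ has area at most $2\pi$. A closed curve of length less than $2\pi$ lies in an open hemisphere, and the area bound forces $\Delta'$ to lie in that hemisphere too. This contradicts the assumption on $L$.
\end{proof}

\begin{lemma}\label{straight}
Let $S$ be a closed connected orientable surface with $\chi(S)\le0$, and let $V$ be a complete, locally $\CAT(\eta^2-1)$ length space. Every Lipschitz map $S\to V$ is Lipschitz homotopic to a map of area at most $\pi(2|\chi(S)|+2)/(1-\eta^2)$.
\end{lemma}

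\begin{proof}
Triangulate $S$ with one vertex, and hence with $2|\chi(S)|+2$ triangles. The universal cover of $V$ is $\CAT(\eta^2-1)$. Replace each edge by the geodesic homotopic to it. By Reshetnyak's theorem \cite{resh}, each of the resulting geodesic triangles is filled by a 1-Lipschitz image of its comparison triangle, which has area less than $\pi/(1-\eta^2)$. The geodesic homotopy joins the old map to the new one.
\end{proof}

\section{The Upper Bound}

Here we construct sweepouts from a generating sequence. We outline the argument in a simple situation before giving the proof in general.

\subsection{The Motivating Example}

Suppose that $N$ is closed and that $\pi_1N$ has two generators. Represent them by geodesic loops at one point, and span the relators by geodesic triangles, one triangle at a time. The number of triangles is uncontrolled, and they may cross one another wildly. We would like to keep their union inside a reachable set of bounded perimeter.

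A new triangle adds almost no volume and less than $2\pi$ of perimeter, so the task is to recover this perimeter before the next step. First enlarge the set for as long as doing so reduces its perimeter. One arrives at a region $Y$ with nearly mean convex boundary, so that $Y$ is itself negatively curved. Its boundary may have large genus. However, the triangles lift to a cover of $Y$ whose fundamental group has two generators, and there a surface of genus at most two surrounds them. The complement of the triangles in the cover is again negatively curved, so the surface can be straightened without crossing them. Its area is then bounded, and the region it encloses projects to the set we need.

The argument sees only the Euler characteristic of the cover. This is why the number of generators can be replaced by the Euler width.

\subsection{The General Case}

\begin{theorem}\label{upper}
Let $N=\HHH/\Gamma$ be a hyperbolic 3-manifold with $\kappa=\kappa(\Gamma)<\infty$. Let $A>4\pi\kappa+14\pi$ and $\delta>0$. Then every compact subset $C$ of the interior of $C(N)$ lies in the last term of an $(A,\delta)$-chain.
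\end{theorem}

If $N$ has finite volume, take $C$ with $\vol(N-C)\le\delta$ and append $N$ to the chain. This gives the upper bound in Theorem \ref{main}.

\begin{proof}
Lemma \ref{region} provides the region $Y$, Lemma \ref{area} recovers the perimeter, and Lemma \ref{order} specifies the order in which triangles are added. An induction then combines the three.

We may assume that $C(N)$ has non-empty interior. Fix $\eta\in(0,1)$ so small that
$$A_0=\frac{4\pi(\kappa+3)}{1-\eta^2}+\eta\qquad\text{satisfies}\qquad A_0+2\pi<A .$$
Call a region $Y\subset N$ \emph{good} if it is connected and $\eta$-convex, and is the union of a compact set and finitely many rank two cusps.

\begin{lemma}\label{region}
Let $E$ be a reachable set with $\Per(E)<A$ that contains a neighborhood of a compact connected set $P$. Then $P$ lies in the interior of a good region that is contained in a reachable set.
\end{lemma}

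\begin{proof}
Add to $E$ a neighborhood of each rank two cusp, with total volume and area so small that the result is reachable. Thus we may assume that $E$ contains an open set $U$ consisting of a bounded neighborhood of $P$ and, disjoint from it, a neighborhood of each rank two cusp.

\emph{Enlarging $E$.} Put $\Phi(F)=\Per(F)+\eta\vol(F)$. Starting with $E^0=E$, let $E^{j+1}$ minimize $\Phi$ among sets $F\supset E^j$ with $\vol(F-E^j)\le\delta$. The perimeters do not increase, so each $E^j$ is reachable. Since $\eta\vol(E^j)\le\Phi(E)$, some step adds volume less than $\delta$. Let $E'$ be the result of that step. Then there is $\delta'>0$ such that
\begin{equation}\label{outer}
\Phi(E')\le\Phi(F)\quad\text{whenever } F\supset E' \text{ and }\vol(F-E')\le\delta'.
\end{equation}

\emph{A smooth region inside $E'$.} Let $D\subset U$ consist of a smooth compact neighborhood of $P$ and a smaller closed horoball neighborhood of each rank two cusp. Choose a vector field $X$ on $D$ with $|X|\le1$ and bounded divergence, equal to the outer unit normal along $\partial D$. In the cusps take the unit normal field of the horospheres. Choose a smooth bounded function $h\ge-\eta$ with $h>\dv X$ on $D$ and $h=-\eta$ outside $U$. Let $F$ minimize
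$$\Psi(F)=\Per(F)-\int_Fh$$
among subsets of $E'$. By (\ref{submod}) and the divergence theorem,
$$\Per(F\cup D)-\Per(F)\le\Per(D)-\Per(F\cap D)\le\int_{D-F}\dv X .$$
Since $h>\dv X$ on $D$, minimality implies that $D\subset F$.

Suppose that $F'$ differs from $F$ inside a ball of volume at most $\delta'$. As $h=-\eta$ outside $E'$, (\ref{outer}) gives $\Psi(F'\cup E')\ge\Psi(E')$. Therefore
$$\Psi(F')\ge\Psi(F'\cap E')+\Psi(F'\cup E')-\Psi(E')\ge\Psi(F).$$
So $F$ is a region with smooth boundary, whose principal curvatures add up to $h\ge-\eta$. Where neither is positive, their product is at most $\eta^2/4$. Hence $F$ is $\eta$-convex.

Let $Y_0$ be the component of $F$ containing $P$. It has finite volume, so by the volume estimate of \S2.2 it meets the thick part of $N$ in a compact set. It therefore meets only finitely many components of the thin part. Margulis tubes are compact, and each cusp in $D$ either lies in $Y_0$ or misses it. Only the rank one cusps remain to be dealt with.

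\emph{Truncating rank one cusps.} Write such a cusp as the quotient of $\{z\ge1\}$, in upper half space with coordinates $(x,y,z)$, by a translation in $x$. The part of it where $y^2+z^2\le r^2$ is compact. The wall $y^2+z^2=r^2$ has principal curvatures $0$ and $-z/r$, whose product is zero. Take $r$ so large that the part of the cusp where $y^2+z^2\ge r^2$ misses both $P$ and $Y_0\cap\{z=1\}$, and so that the wall is transverse to $\partial Y_0$. Discard the part of $Y_0$ beyond the wall.

This creates a compact corner of the form $\{\max(f,g)\le0\}$. Round it by replacing $\max(f,g)$ with $g+s\,\theta((f-g)/s)$ for small $s>0$. Here $\theta$ is smooth, $\theta(u)=\max(u,0)$ for $|u|\ge1$, and $\theta''>0$ on $(-1,1)$. The Hessian of the new function is
$$\theta'\,\mathrm{Hess}\,f+(1-\theta')\,\mathrm{Hess}\,g+s^{-1}\theta''\,(df-dg)^2 .$$
Where $s^{-1}\theta''$ exceeds a suitable constant, the new boundary has a positive principal curvature, by transversality. Elsewhere $\theta'$ is close to $0$ or $1$ when $s$ is small. There the second fundamental form is a small perturbation of that of $\{f=0\}$ or $\{g=0\}$, plus a positive semidefinite form. The condition defining $\eta$-convexity is open, and is preserved by adding a positive semidefinite form. So the rounded region is $\eta$-convex. Its component containing $P$ is good and lies in $E'$.
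\end{proof}

Next we describe the polyhedra to be enclosed. The limit set of $\Gamma$ does not lie in a circle, so four of its points span an ideal tetrahedron with an interior point $o$. Pairs of fixed points of loxodromic elements are dense among pairs of limit points. Passing to high powers, we find $a,b\in\Gamma$ such that $o$ lies in the interior of the tetrahedron $\Sigma$ with vertices $a^{\pm1}o$, $b^{\pm1}o$.

Let $\tau_t$ be a family of concentric regular tetrahedra about $o$, of circumradius $t$, with vertices on four fixed rays. For a non-empty finite set $S\subset\Gamma$, let $Q_t(S)$ be the convex hull of $\bigcup_{g\in S}g\tau_t$. If $t<t'$, then $Q_t(S)$ lies in the interior of $Q_{t'}(S)$. So for given $S_1,\ldots,S_k$, there is at most one $t$ for which the $Q_t(S_i)$ have a common point but no common interior point. Call $t$ \emph{admissible} if it avoids these countably many values and $\tau_t$ lies in the interior of $\Sigma$.

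A \emph{labelled complex} is a finite 2-complex $K$ with one vertex and triangular 2-cells, whose oriented edges are labelled by elements of $\Gamma$ so that the product around each 2-cell is trivial. We require $K$ to have edges labelled $a$ and $b$. The labels define a map $K\to N$ that sends the vertex to the image of $o$, and each cell to the image of a geodesic simplex, possibly degenerate. For a cell $\sigma$ this simplex has vertex set $So$ for some $S\subset\Gamma$, and we write $Q_t(\sigma)=Q_t(S)$. Let $P_t(K)\subset N$ be the union of the images of the $Q_t(\sigma)$.

\begin{lemma}\label{area}
Let $K$ be a labelled complex, let $t$ be admissible, and let $Y$ be a good region containing $P_t(K)$ in its interior. Let $\Pi$ be the image of $\pi_1K$ in $\pi_1Y$. Then there is a set $Z$ with $P_t(K)\subset Z\subset Y$ and
$$\Per(Z)\le\frac{4\pi\,\chi_-(\Pi)}{1-\eta^2}+\eta .$$
\end{lemma}

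\begin{proof}
The region $Y$ is complete and locally $\CAT(\eta^2-1)$. Hence it is aspherical and irreducible, and $\Pi$ is a 3-manifold group. Let $\hat Y$ be the cover of $Y$ with fundamental group $\Pi$. The map of $K$ lifts to $\hat Y$, and each convex polyhedron $Q_t(\sigma)$ lifts along with $\sigma$. Let $\hat P$ be the union of these lifts, and let $V=\hat Y-\operatorname{int}\hat P$. Each component of $V$ is complete in its length metric.

We claim that $V$ is locally $\CAT(\eta^2-1)$. Only points $p\in\partial\hat P$ need attention. Near $p$, the set $\hat P$ is a union of finitely many polyhedra of the form $Q_t(S)$, each with $p$ on its boundary. Since $t$ is admissible, they have a common interior point. The link $L$ of $\hat P$ at $p$ is therefore a union of convex spherical polygons, each lying in a closed hemisphere, with a common interior point. Thus $L$ is a star-shaped polygonal disk.

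If $p$ fails to be a vertex of one of these polyhedra, then $L$ contains two antipodal points. Otherwise, since $K$ has just one vertex, $p$ is a vertex of the lift of $\tau_t$ at the base point. The polyhedra of the edges $a$ and $b$ contain this lift at both of their ends. So $L$ contains the directions from an interior point of $\Sigma$ to its four vertices. In neither case does $L$ lie in an open hemisphere. By Lemma \ref{link}, the link of $V$ at $p$ is $\CAT(1)$, and so $V$ is $\CAT(-1)$ near $p$ \cite[II.3.14]{BH}. This proves the claim.

By Theorem \ref{simon}, there is a compact submanifold $R$ of the interior of $\hat Y$ such that $\hat P\subset\operatorname{int}R$ and the inclusion of $R$ is a homotopy equivalence. Then $\chi(\partial R)=2\chi(\Pi)$. No component of $\partial R$ is a sphere, because $R$ is aspherical and $\Pi\ne1$. Let $m$ be the number of components of $\partial R$.

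Given $d\ge1$, take a connected $d$-fold cover of each component of $\partial R$ and apply Lemma \ref{straight} to it in $V$. The resulting 2-cycle has area at most
$$\alpha_d=\frac{\pi\,\bigl(4d\,\chi_-(\Pi)+2m\bigr)}{1-\eta^2}.$$
It bounds the Lipschitz 3-chain made of $d$ copies of $R$ and the tracks of the homotopies. Attach an open exterior collar to $\hat Y$, and let $u$ be the local degree of this chain. The function $u$ is integer valued, has compact support in $\hat Y$, and has total variation at most $\alpha_d$. Because the homotopies stay in $V$, it equals $d$ almost everywhere on $\hat P$. By the coarea formula, one of the sets $\hat Z=\{u\ge j\}$ with $1\le j\le d$ has perimeter at most $\alpha_d/d$.

Let $v(y)$ be the number of points of $\hat Z$ lying over $y\in N$. The total variation of $v$ is at most $\Per(\hat Z)$. By the coarea formula again, $Z=\{v\ge1\}$ has perimeter at most $\alpha_d/d$. It lies between $P_t(K)$ and $Y$, and the lemma follows on taking $d$ large.
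\end{proof}

The set $C$ lies in the image of the convex hull of finitely many orbit points $\gamma_1o,\ldots,\gamma_ro$, where $r\ge4$. Let $g_1,g_2,\ldots$ be a generating sequence that realizes $\kappa$, and put
$$G_0=\langle a\rangle,\qquad G_1=\langle a,b\rangle,\qquad G_{i+1}=\langle a,b,g_1,\ldots,g_i\rangle .$$
By Lemma \ref{onegen}, $\chi_-(G_i)\le\kappa+2$ for all $i$. Choose $n\ge1$ such that $G_n$ contains all the $\gamma_k$.

\begin{lemma}\label{order}
There are labelled complexes $K_0\subset K_1\subset\cdots\subset K_q$ with the following properties.
\begin{enumerate}
\item $K_0$ consists of the edges $a$ and $b$.
\item $K_{j+1}$ is the union of $K_j$ and one closed edge or triangle $\sigma_{j+1}$.
\item Each $\pi_1K_j$ is generated by one element together with a subgroup that maps isomorphically onto some $G_i$.
\item Every triangle spanned by three of the points $\gamma_ko$ projects into the image of $K_q$.
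\end{enumerate}
\end{lemma}

\begin{proof}
Suppose we have a complex whose fundamental group maps isomorphically onto $G_i$. For $i=0$ this is the edge $a$. Attach an edge labelled by the next generator. Since $G_{i+1}$ is finitely presented, the kernel of the map onto $G_{i+1}$ is normally generated by finitely many edge loops $e_1\cdots e_l$, and we may take $l\ge3$.

Fill each such loop by a fan. For $k=2,\ldots,l-2$ in turn, attach a triangle whose sides are the edge representing $e_1\cdots e_{k-1}$, the edge $e_k$, and a new edge representing $e_1\cdots e_k$. Then attach a last triangle along the edge representing $e_1\cdots e_{l-2}$ and the edges $e_{l-1}$ and $e_l$. Each attachment is surjective on fundamental groups, so (3) holds throughout. At the end the fundamental group is $G_{i+1}$.

On reaching $G_n$, use fans in the same way to introduce edges labelled $\gamma_k^{-1}\gamma_l$, and then attach the triangles required by (4). This leaves the fundamental group unchanged.
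\end{proof}

We can now carry out the induction. As $t\to0$, the volume of $Q_t(\sigma)$ tends to zero and its boundary area tends to twice the area of $\sigma$, which is less than $2\pi$. Projection to $N$ increases neither volume nor perimeter. So we can choose admissible values $t_0>t_1>\cdots>t_q$ so small that the image of each $Q_{t_0}(\sigma_j)$ has volume at most $\delta$ and the image of each $Q_{t_j}(\sigma_{j+1})$ has perimeter at most $2\pi$. We also arrange that $P_{t_0}(K_0)$ has volume at most $\delta$ and perimeter at most $A_0$.

We claim that each $P_{t_j}(K_j)$ lies in a reachable set of perimeter at most $A_0$. This is clear for $j=0$. Given such a set for $j$, add to it the image of $Q_{t_j}(\sigma_{j+1})$. The result has perimeter at most $A_0+2\pi<A$, so it is reachable. It contains $P_{t_j}(K_{j+1})$, which is a neighborhood of $P_{t_{j+1}}(K_{j+1})$. By Lemma \ref{region}, the latter set lies in the interior of a good region $Y_{j+1}$ that is contained in a reachable set.

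Let $\Pi$ be the image of $\pi_1K_{j+1}$ in $\pi_1Y_{j+1}$. A subgroup of $\pi_1K_{j+1}$ that injects into $\Gamma$ also injects into $\pi_1Y_{j+1}$. So $\Pi$ is generated by a copy of some $G_i$ and one more element, and Lemma \ref{onegen} gives $\chi_-(\Pi)\le\kappa+3$. By Lemma \ref{area}, there is a set of perimeter at most $A_0$ lying between $P_{t_{j+1}}(K_{j+1})$ and $Y_{j+1}$. Lemma \ref{trim} now proves the claim for $j+1$.

It remains to see that $C\subset Y_q$. The convex hull of the $\gamma_ko$ is the union of the tetrahedra they span. By Lemma \ref{order}(4), the boundary of each such tetrahedron projects into $Y_q$. It is null-homotopic there, since $Y_q$ is aspherical. A lift of the null-homotopy to $\HHH$ must cover the tetrahedron. Hence $C\subset Y_q$, and $Y_q$ lies in a reachable set. Theorem \ref{upper} is proved.
\end{proof}

\section{The Lower Bound}

We now go in the other direction, and construct a generating sequence from a sweepout.

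\begin{theorem}\label{lower}
There is a universal constant $c>0$ such that $c\,\kappa(\Gamma)\le W(N)$ for every hyperbolic 3-manifold $N=\HHH/\Gamma$ of finite volume.
\end{theorem}

\begin{proof}
The plan is to replace the thick part of $N$ by a graph, and to read off from a sweepout an ordering of its vertices in which every initial segment has small boundary. We then rearrange the ordering so that the initial segments are connected. Each of them determines a subgroup. Because $N$ has no $L^2$-homology, the Euler characteristic of this subgroup is controlled by the boundary of the segment. All constants $c_i$ below are universal.

Fix $\epsilon>0$ so small that the Margulis Lemma describes the set $\{\inj_N<2\epsilon\}$. Call the components of $\{\inj_N<\epsilon\}$ \emph{thin pieces}. They are tubes and rank two cusps, and each is bounded by a torus. Their lifts to $\HHH$ are convex and at least $2\epsilon$ apart. The complement of the thin pieces is compact and connected. Let $\mathcal X$ be a maximal $\rho$-separated subset of this complement, where $\rho=\epsilon/10$, and let $B_x$ be the open $\rho$-ball about $x$.

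Join $x,y\in\mathcal X$ by an edge if $B_x$ meets $B_y$. The resulting graph is finite and connected, and its degrees are at most $c_1$. For $S\subset\mathcal X$, let $\partial S$ be the set of edges joining $S$ to $\mathcal X-S$. Fix $A>W(N)$.

\begin{lemma}\label{ordering}
The set $\mathcal X$ can be ordered so that every initial segment $S$ spans a connected subgraph and satisfies $|\partial S|\le c_2(A+1)$.
\end{lemma}

\begin{proof}
Let $v$ be the volume of a $\rho$-ball, and take an $(A,v/6)$-chain $E_0,\ldots,E_n=N$. Let $i(x)$ be the first index with $\vol(E_i\cap B_x)\ge v/2$. Order $\mathcal X$ so that $i(x)$ does not decrease.

Let $S$ be an initial segment, and let $i$ be the largest value of $i(x)$ on $S$. Suppose that $x\in S$ is adjacent to $y\notin S$. Then $E_i$ fills at least half of $B_x$ and, since $i(y)\ge i$, at most two thirds of $B_y$. Both balls lie in the embedded ball of radius $3\rho$ about $x$. By the relative isoperimetric inequality, $E_i$ has a definite amount of perimeter in that ball. These balls have bounded overlap, so $|\partial S|\le c_3A$.

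Recall that a \emph{path decomposition} of a graph is a sequence of vertex sets $V_1,V_2,\ldots$ such that both ends of each edge lie in a common $V_k$, and the sets containing a given vertex form a non-empty interval. If the ordering above is $x_1,x_2,\ldots$, let $V_k$ consist of $x_k$ and those earlier vertices that have a neighbor $x_l$ with $l\ge k$. This is a path decomposition with $|V_k|\le c_3A+1$.

Dereniowski \cite{der} proved that if a connected graph has a path decomposition by sets of size at most $w+1$, then it has one by sets $V_k'$ of size at most $2w+2$ such that every union $V_1'\cup\cdots\cup V_k'$ spans a connected subgraph. Using this, reorder $\mathcal X$ by listing the vertices of $V_1'$, then the new vertices of $V_2'$, and so on, keeping each initial segment connected. If
$$V_1'\cup\cdots\cup V_{k-1}'\subset S\subset V_1'\cup\cdots\cup V_k',$$
then every edge of $\partial S$ has an end in $V_k'$. Thus $|\partial S|\le c_1(2c_3A+2)$.
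\end{proof}

For $S\subset\mathcal X$, let $Z_S$ be the union of the balls $B_x$ with $x\in S$ and of all thin pieces meeting these balls. If $S$ spans a connected subgraph, then $Z_S$ is connected, and we let $H_S$ be the image of $\pi_1Z_S$ in $\Gamma$.

We will use a consequence of van Kampen's theorem. If a space is a finite union of connected open sets, then the ranks of the fundamental groups of its components add up to at most the sum of the ranks for the open sets, plus the number of components of their pairwise intersections. In our situation, each ball meets at most one thin piece, and does so in a convex set. Two balls also meet in a convex set. In particular, $H_S$ is finitely generated.

\begin{lemma}\label{euler}
If $S$ spans a connected subgraph, then $\chi_-(H_S)\le c_4|\partial S|$.
\end{lemma}

\begin{proof}
The open sets $Z_S$ and $Z_{\mathcal X-S}$ cover $N$. Let $I$ be their intersection. Since $b_1(N;\Gamma)=0$, the Mayer--Vietoris sequence and (\ref{betti}) give
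$$\chi_-(H_S)\le b_1(Z_S;\Gamma)\le b_1(I;\Gamma).$$
The set $I$ is the union of the lenses $B_x\cap B_y$, one for each edge of $\partial S$, and of those thin pieces that meet both a ball of $S$ and a ball of $\mathcal X-S$. The boundary torus of such a thin piece is connected, is covered by balls, and meets balls of both kinds. So it meets one of the lenses, and there are at most $|\partial S|$ such thin pieces.

Each lens is convex. It meets boundedly many other lenses and at most one thin piece, always in a convex set. The fundamental group of a thin piece has rank at most two. Hence the ranks of the fundamental groups of the components of $I$ add up to at most $c_4|\partial S|$. Applying (\ref{betti}) to each component finishes the proof.
\end{proof}

Let $S_1\subset S_2\subset\cdots$ be the initial segments given by Lemma \ref{ordering}, and use the first vertex as base point. The groups $H_{S_k}$ increase to $\Gamma$, since $Z_{\mathcal X}=N$. The set $Z_{S_{k+1}}$ is obtained from $Z_{S_k}$ by adding one ball and at most one thin piece, and a newly added thin piece is disjoint from $Z_{S_k}$. So $H_{S_{k+1}}$ is generated by $H_{S_k}$ and at most $c_5$ further elements, and $H_{S_1}$ needs at most $c_5$ generators.

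List all these elements in order. By Lemmas \ref{onegen}, \ref{ordering} and \ref{euler}, every initial segment of the list generates a subgroup with $\chi_-\le c_2c_4(A+1)+c_5$. Therefore $\kappa(\Gamma)\le c_6(W(N)+1)$. Finally, $N$ contains an embedded $\epsilon$-ball, so $W(N)\ge2\pi(\cosh\epsilon-1)$ by Lemma \ref{halfball}. This proves Theorem \ref{lower}, and with it Theorem \ref{main}.
\end{proof}

\section{Some Consequences}

We begin with embedded balls. No assumption is made here about cusps or finite generation.

\begin{corollary}\label{ball}
If the convex core of a hyperbolic 3-manifold $N$ contains an embedded ball of radius $R$, then $\cosh R\le2\kappa(\pi_1N)+8$.
\end{corollary}

\begin{proof}
We may assume that $\kappa=\kappa(\pi_1N)$ is finite. Every smaller concentric closed ball lies in the interior of $C(N)$. Applying Theorem \ref{upper} and Lemma \ref{halfball} to these balls gives $2\pi(\cosh R-1)\le4\pi\kappa+14\pi$.
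\end{proof}

When the boundary is incompressible, one can bound the injectivity radius itself. The next statement contains the main theorem of \cite{fan}, with an explicit constant.

\begin{corollary}
Let $N=\HHH/\Gamma$, where $\Gamma$ is finitely generated, nonabelian and freely indecomposable. Then $\inj_N(x)\le2\arccosh(2\kappa(\Gamma)+8)$ for every $x\in C(N)$.
\end{corollary}

\begin{proof}
Put $R=\arccosh(2\kappa(\Gamma)+8)$, and suppose that $\inj_N(x)>R$. By Corollary \ref{ball}, some point $y\in\partial C(N)$ lies within distance $R$ of $x$. The components of $\partial C(N)$ are incompressible, and they are hyperbolic surfaces in their length metrics \cite{EM}. Each has area at most $4\pi\chi_-(\Gamma)\le4\pi\kappa(\Gamma)$, which is less than the area of a hyperbolic disk of radius $R$. Hence $\inj_N(y)\le R$, and so $\inj_N(x)\le2R$.
\end{proof}

The last corollary uses both halves of Theorem \ref{main}. The \emph{Cheeger constant} $h(N)$ of a closed manifold is the infimum of $\Per(E)/\vol(E)$ over sets with $0<\vol(E)\le\vol(N)/2$.

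\begin{corollary}
Let $N_i$ be regular covers of a closed hyperbolic 3-manifold $N$, of finite degrees $d_i\to\infty$. Then $\inf h(N_i)>0$ if and only if $\liminf\kappa(\pi_1N_i)/d_i>0$.
\end{corollary}

\begin{proof}
Some term of a chain nearly bisects the volume, so $W(N_i)\ge h(N_i)\,d_i\vol(N)/2$. The upper bound of Theorem \ref{main} now gives one implication.

For the other, pass to a subsequence with $h(N_i)\to0$. By the lower bound of Theorem \ref{main}, it suffices to show that $W(N_i)/d_i\to0$. Tile $N_i$ by copies of a Dirichlet domain for $N$. The dual graph is a Cayley graph of the deck group $G=G_i$, of some fixed degree $\ell$. Its Cheeger constant $\lambda=\lambda_i$ tends to zero as well \cite[Theorem 4.3.2]{lubotzky}. We will order $G$ so that the boundary of every initial segment has $o(|G|)$ edges. Filling the tiles in this order, each by concentric balls, then gives $W(N_i)=o(d_i)$.

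Let $S\subset G$ satisfy $|S|\le|G|/2$ and $|\partial S|=\lambda|S|$. Then $|S|>|G|/4$ by \cite[Lemma 2.1]{lack1}. Let $d(x,y)$ be the proportion of $g\in G$ for which $gS$ contains exactly one of $x$ and $y$. This is a left-invariant pseudometric. Its mean value is at least $3/8$, and adjacent vertices are at distance at most $2|\partial S|/|G|\le\lambda$.

Put $\theta=\lambda^{1/3}$, and assume that $\lambda\le1$. Follow an edge path from a vertex $x$ to a vertex at distance at least $3/8$. For each integer $j$ with $0\le j\le1/(8\theta)$, the path contains a vertex whose distance from $x$ lies in $[3j\theta,3j\theta+\theta]$. The open $\theta$-balls about these vertices are disjoint. All such balls have the same size, so each has at most $8\theta|G|$ elements.

Choose $m=\lceil\theta^{-2}\rceil$ translates of $S$ independently at random, and consider the partition of $G$ that they generate. Two random vertices lie in the same part with probability at most $8\theta+(1-\theta)^m\le9\theta$. So for some choice of translates, every part has at most $3\sqrt\theta\,|G|$ elements. At most $m|\partial S|\le\theta|G|$ edges join different parts. If we list the parts one after another, the boundary of every initial segment has at most $(\theta+3\ell\sqrt\theta)|G|$ edges, as required.
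\end{proof}

\begin{remark}\label{example}
The lower bound of Theorem \ref{main} fails if the Euler width is replaced by the rank. Let $N$ be closed, and let $\phi:\pi_1N\to\mathbb Z$ be a surjection that does not come from a fibration. The ranks of the associated finite cyclic covers grow linearly with the degree \cite{DFV}. Their widths are bounded, since the copies of $N$ cut along a surface dual to $\phi$ can be filled one after another. By Theorem \ref{lower} their Euler widths are bounded too. Thus the hypothesis of bounded Euler width is strictly weaker than that of Conjecture \ref{mcm}.

We have proved the lower bound only for manifolds of finite volume, and we have not tried to optimize $c$ or the additive constants. Theorem \ref{main} concerns the largest stage of a sweepout, and it does not by itself compare the rank with the Heegaard genus.
\end{remark}

\end{document}
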